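\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Jb}{\overline{J}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\title[General Fano threefolds in characteristic $p$]
{Rationality of general Fano threefolds\\ in every characteristic}
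\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The rationality problem is solved for the general member of each of the 105
families of smooth Fano threefolds over any algebraically closed field of
positive characteristic, including $\overline{\FF}_2$. In 88 families every
member is rational. In the other 17, all members of a dense Zariski open subset
are irrational. In particular, geometrically irrational Gushel--Mukai
threefolds, quartic double solids and double Veronese cones exist over finite
fields of every characteristic. The proof reduces intermediate Jacobians modulo
$p$ and follows an ordinary factor, coming from a cubic threefold, through
degenerations in mixed characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Smooth complex Fano threefolds form 105 families, and the rationality of their
general members has long been understood. The answer singles out the following
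17 families, given with their usual numbers.

\begin{center}
\small
\begin{tabular}{ll}
\hline
1-1 & sextic double solids\\
1-2, 1-3, 1-4 & complete intersections of type $(4)$, $(2,3)$, $(2,2,2)$\\
1-5 & Gushel--Mukai threefolds\\
1-7 & prime Fano threefolds of degree $14$\\
1-11, 1-12, 1-13 & double Veronese cones, quartic double solids, cubics\\
2-1, 2-3, 2-5 & blow-ups of 1-11, 1-12, 1-13 along an elliptic curve\\
2-11 & blow-ups of a cubic along a line\\
2-6 & divisors of bidegree $(2,2)$ in $\PP^2\times\PP^2$\\
2-2, 2-8, 3-1 & double covers of $\PP^1\times\PP^2$, $\Bl_q\PP^3$, $(\PP^1)^3$\\
\hline
\end{tabular}
\end{center}

\begin{thm}[see \cite{IP}, \cite{AB}]\label{thm:complex}
Over $\CC$, the general member of each of these $17$ families is irrational.
Every member of the other $88$ families is rational.
\end{thm}

In characteristic $p>0$, Tanaka \cite{Ta} has recently shown that there are again
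105 irreducible families. Less is known about their rationality. Smooth cubic
threefolds are irrational, by Murre \cite{Mu} for $p\ne2$ and by Ciurca \cite{Ci}
for $p=2$, and Kanemitsu and Tanaka \cite{KaT} deduced the same for the family
1-7. For $p\neq 2$, Beauville's theory of Prym varieties \cite{Be} applies to
threefolds birational to conic bundles, and Achter, Casalaina-Martin and Vial
\cite{ACMV} treated very general nodal quartic double solids. The method of
maximal singularities offers another approach to the families of smallest
degree.

Neither of the two usual ways of passing from $\CC$ to characteristic $p$ gives
the whole answer. Spreading out loses an unspecified finite set of primes.
Degenerating to an irrational variety gives results on very general members,
which say nothing over $\overline{\FF}_p$. We obtain a statement free of both
restrictions.

\begin{thm}\label{thm:main}
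Let $k$ be an algebraically closed field of characteristic $p>0$.
\begin{enumerate}
\item In each of the $17$ families above, there is a dense Zariski open subset
all of whose members over $k$ are irrational.
\item Every smooth Fano threefold over $k$ in one of the other $88$ families is
rational.
\end{enumerate}
\end{thm}

\begin{cor}
For every prime $p$, each of the $17$ families has a geometrically irrational
member defined over a finite field of characteristic $p$.
\end{cor}

Part (1) concerns general members. We do not prove that every smooth member of
these families is irrational in characteristic $p$.

The obstruction used is that of Clemens and Griffiths \cite{CG}. Over $\CC$, one
verifies it for a general member by degeneration, as done by Beauville \cite{Be}
and Collino \cite{Co}; see Zhang \cite{Zh} for the complete list of families. In
characteristic $p$ it was formulated by means of Chow groups in \cite{Mu} and
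\cite{BW}. The difficulty in combining the two is that $\ell$-adic cohomology sees
an abelian variety only up to $p$-power isogeny, and such isogenies do not
preserve Jacobians. We deal with it by integral $p$-adic Hodge theory and by the
rigidity of ordinary abelian varieties in complete families. The latter idea goes
back to Raynaud and Oort, cf.\ \cite{Oo}.

Section 2 collects the results that we quote. In Section 3 we attach a
principally polarized abelian variety to every Fano threefold in characteristic
$p$ and prove the Clemens--Griffiths criterion for it. Section 4 compares a
degeneration over $\CC$ with its reduction modulo $p$. In Section 5 we connect
the irrational families to the cubic by explicit degenerations and prove
Theorem \ref{thm:main}(1). Part (2) is proved in Section 6.

\section{Preliminaries}

\subsection{Fano threefolds}\label{ss:fano}

All Fano threefolds are smooth. Put $W=W(k)$. We use the following results.

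\begin{thm}[Kawakami--Tanaka {\cite[Theorems A, B, C]{KT}}]\label{thm:KT}
A Fano threefold $X$ over $k$ lifts to $W$, its crystalline cohomology is torsion
free, and $H^j(X,\Omega^i_X\otimes L)=0$ for $L$ ample and $i+j>3$.
\end{thm}

\begin{thm}[Tanaka {\cite[Theorem 1.1 and Section 3]{Ta}}]\label{thm:Ta}
For each of the $105$ numbers there is a smooth projective family over an
irreducible $k$-variety $U$ whose fibers are exactly the Fano threefolds with
that number. The number is constant in smooth families of Fano threefolds over a
connected noetherian base, also in mixed characteristic.
\end{thm}

Theorem \ref{thm:main}(1) says that the rational fibers are not Zariski dense in
$U$. If they were, countably many of them would be dense. These fibers, their
birational maps to $\PP^3$ and the family would descend to a countable
algebraically closed subfield. The descended family would still contain every
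threefold with the given number, since anticanonically polarized varieties have
Isom schemes of finite type. Part (2) also reduces to a countable subfield.

\emph{From now on $k$ is countable.} We can then fix an isomorphism between $\CC$
and an algebraic closure of $W[1/p]$. We write $O$ for the ring of integers of a
finite extension of $W[1/p]$, enlarged whenever necessary, and $\pi$ for a
uniformizer. The letter $\ell$ denotes a prime different from $p$.

\subsection{Abelian varieties}

We abbreviate ``principally polarized abelian variety'' to p.p.a.v. Products and
\emph{factors} are always understood in the polarized sense. A homomorphism
$f:A\to A'$ of p.p.a.v.\ with $f^*\Theta'=\Theta$ makes $A$ a factor of $A'$. By
a \emph{Jacobian} we mean a product of Jacobians of smooth curves. Over an
algebraically closed field the decomposition into indecomposable factors is
unique, so a factor of a Jacobian is a Jacobian.

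A p.p.a.v.\ over a discretely valued field acquires semiabelian reduction over a
finite extension. The abelian quotient of this reduction is a p.p.a.v., called
the \emph{abelian part}. Let $\cA_g^*$ be the minimal compactification of the
coarse moduli scheme $\cA_g$. It is projective over $\ZZ$, its geometric points
correspond to the p.p.a.v.\ of dimension $\le g$, and a moduli point specializes
to the moduli point of the abelian part \cite[V.2.3]{FC}. The Jacobians form a
closed subset of $\cA_g^*$, namely the image of the moduli space of stable
curves.

\subsection{Limits of intermediate Jacobians}

A smooth projective rationally connected complex threefold $X$ has an
intermediate Jacobian $J(X)$, which is a p.p.a.v. Its indecomposable factors that
are not Jacobians are birational invariants of $X$ \cite{CG}. The next lemma is
standard.

\begin{lem}\label{lem:limit}
Consider a projective semistable degeneration of rationally connected threefolds
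over a disc. Suppose that the central fiber $X_0=\bigcup Y_i$ has no triple
points, that the $Y_i$ are rationally connected, and that the double surfaces are
rational. Then the abelian part of $J(X_t)$ at $t=0$ is $\prod J(Y_i)$.
\end{lem}

\begin{proof}
The double surfaces have no odd cohomology. Hence
$H^3(X_0,\ZZ)\to\bigoplus H^3(Y_i,\ZZ)$ is surjective, with kernel of weight
$\le2$. The map $H^3(X_0,\ZZ)\to H^3(X_t,\ZZ)$ therefore induces, modulo torsion,
a morphism of integral Hodge structures
$\bigoplus H^3(Y_i,\ZZ)\to \Gr^W_3H^3_{\lim}$ which respects the intersection
forms. It is a rational isomorphism by the weight spectral sequence. Its source
is unimodular, so it is an isomorphism.
\end{proof}

\section{Intermediate Jacobians modulo $p$}

\subsection{Definition}

A \emph{model} is a smooth projective $O$-scheme $\cX$ such that $\cX_\CC$ is a
rationally connected threefold. Let $X$ be its special fiber, and put
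$J=J(\cX_\CC)$. The isomorphism
\[
\alpha:H_1(J,\ZZ)\longrightarrow H^3(\cX_\CC,\ZZ)/\text{torsion}
\]
is an integral Hodge class of degree $4$ on $J\times\cX_\CC$. By \cite{BS}, the
group $H^3(\cX_\CC,\QQ)$ is supported on a divisor. So $\alpha$ is algebraic with
rational coefficients, by the Lefschetz theorem on $(1,1)$-classes.

After enlarging $O$, the p.p.a.v.\ $J$ and a cycle representing $\alpha$ are
defined over $O[1/p]$. Then $T_\ell J$ is unramified, and $J$ extends to a
principally polarized abelian scheme $\cJ$ over $O$. We denote its special fiber
by $\Jb(\cX)$.

Since $\cJ\times_O\cX$ is regular and projective, $\alpha$ is the class of a
rational combination of second Chern characters of vector bundles on this
scheme. Let $z$ be the same combination on $\Jb(\cX)\times X$. By smooth base
change, $z$ induces the isomorphism
$\alpha\otimes\ZZ_\ell:T_\ell\Jb(\cX)\to H^3(X,\ZZ_\ell(2))/\text{torsion}$.

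\begin{lem}\label{lem:crys}
The class $z$ identifies the isocrystals $H^1_{\rm crys}(\Jb(\cX))^\vee[1/p]$ and
$H^3_{\rm crys}(X)[1/p]$, up to a Tate twist. If $H^*_{\rm crys}(X/W)$ is torsion
free, the crystalline class of $z$ is integral.
\end{lem}

\begin{proof}
The crystalline comparison isomorphism is functorial and multiplicative. By the
splitting principle, it therefore transforms the Galois equivariant map
\[
H^4(\PP^2_\CC,\QQ_p)\to H^4(J\times\cX_\CC,\QQ_p),\qquad h^2\mapsto\alpha,
\]
where $h$ is the hyperplane class, into the map $h^2\mapsto z$ on crystalline
cohomology. This gives the first assertion.

For the second we use \cite[Theorem 14.6]{BMS}. It says that if $H^i_{\rm crys}$
and $H^{i+1}_{\rm crys}$ of the special fiber of a smooth proper $O$-scheme are
torsion free, then so is the \'etale cohomology $H^i(\ZZ_p)$ of its geometric
generic fiber, and the lattice $H^i_{\rm crys}$ is the base change to $W$ of the
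Breuil--Kisin module of $H^i(\ZZ_p)$. This module is functorial in the Galois
lattice. The theorem applies to $\PP^2_O$ and to $\cJ\times_O\cX$. As
$h^2\mapsto\alpha$ respects the \'etale lattices, $h^2\mapsto z$ respects the
crystalline ones.
\end{proof}

\begin{prop}\label{prop:CG}
Let $X$ be a Fano threefold over $k$ and let $\cX$ be a model with special fiber
$X$.
\begin{enumerate}
\item Up to isomorphism, the p.p.a.v.\ $J(X):=\Jb(\cX)$ does not depend on $\cX$.
\item If $X$ is rational, then $J(X)$ is a Jacobian.
\end{enumerate}
\end{prop}

\begin{proof}
We omit Tate twists. Suppose that $A$ is a p.p.a.v.\ over $k$, and that an
algebraic correspondence with rational coefficients induces maps
$\beta:H^3(X)\to H_1(A)$ with the following properties. They are integral in
crystalline cohomology and in $\ell$-adic cohomology for every $\ell\neq p$, and
the $\ell$-adic ones respect the pairings up to a sign.

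The correspondence $\beta\circ z$ acts on $H_1$, in all these theories, through
one element $f\in\Hom(\Jb(\cX),A)\otimes\QQ$. By Theorem \ref{thm:KT} and Lemma
\ref{lem:crys}, $f$ is integral on the Tate modules and on the Dieudonn\'e
module. Thus $f$ is a homomorphism. We have $f^*\Theta_A=\pm\Theta$, and the sign
is $+$ by positivity. So $\Jb(\cX)$ is a factor of $A$.

For (1), take $A=\Jb(\cX')$, where $\cX'$ is a second model, and let $\beta$ be
the transpose of its class $z'$. The two p.p.a.v.\ have the same dimension, hence
are isomorphic.

For (2), resolve a birational map $\PP^3\dashrightarrow X$ as in \cite{Mu}. By
\cite{Ab}, \cite{CP}, there is a birational morphism $Y\to X$, where $Y$ is
obtained from $\PP^3$ by successively blowing up points and smooth curves $C_i$.
Take $A=\prod J(C_i)$ and
\[
\beta:H^3(X)\longrightarrow H^3(Y)\simeq\bigoplus H^1(C_i).
\]
This map is built from pull-backs and Gysin maps between smooth projective
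varieties, so it is integral in each theory. It respects the pairings up to sign
by the blow-up formula.
\end{proof}

\subsection{Families}\label{ss:families}

Let $B$ be a smooth $W$-scheme carrying a smooth projective family of threefolds
with rationally connected complex fibers. The period map
$\varphi:B_\CC\to\cA_{g,\CC}$ is algebraic, hence defined over some $O[1/p]$. The
closure $\Gamma$ of its graph in $B_O\times\cA_g^*$ is flat over $O$ and proper
over $B_O$. By flatness, the $k$-points of $\Gamma$ are exactly the pairs
$(b,\Jb(\cX_{\tilde b}))$, where $\tilde b$ is a lift of $b\in B(k)$ to a finite
extension of $O$. Also, by the valuative criterion, $\varphi$ extends to a
morphism on an open subset $B^\circ\subset B_O$ whose special fiber is dense in
$B_k$.

\begin{cor}\label{cor:open}
If one of the $105$ families contains a threefold $X$ such that $J(X)$ is not a
Jacobian, then it has a dense open subset of irrational members.
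\end{cor}

\begin{proof}
Theorem \ref{thm:KT} gives $H^2(T_X)=H^2(\OO_X)=0$ and Kodaira vanishing. So the
Hilbert scheme $B$ of Fano threefolds embedded by $|-mK|$ is smooth over $W$. By
Proposition \ref{prop:CG}(1), the set of $b\in B(k)$ for which $J(X_b)$ is a
Jacobian is the image of a closed subset of $\Gamma_k$. It is therefore closed.
The family over $U$ of Theorem \ref{thm:Ta} is locally pulled back from $B$, and
$U$ is irreducible. We conclude by Proposition \ref{prop:CG}(2).
\end{proof}

\begin{defn}
A model $\cY$ is a \emph{seed} if $\Jb(\cY)$ is ordinary and is not a Jacobian.
\end{defn}

\begin{lem}\label{lem:cubic}
A cubic threefold over $W$ with general reduction is a seed.
\end{lem}

\begin{proof}
Ciurca \cite[Theorem B and Sections 4--6]{Ci} extends the intermediate Jacobian
to a principally polarized abelian scheme over the space of smooth cubics over
$\ZZ$. Its fiber at a general cubic over $k$ is a Prym variety of dimension $5$
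whose theta divisor has exactly one singular point. The theta divisor of a
Jacobian of dimension $5$ has a singular locus of positive dimension. Finally, a
general hypersurface over $k$ is ordinary \cite{Il}. So $H^3_{\rm crys}$ has
slopes $1$ and $2$, and $\Jb$ is ordinary by Lemma \ref{lem:crys}.
\end{proof}

\section{From a degeneration over $\CC$ to a degeneration over $k$}

Put $R=O[[t]]$. One can specialize a p.p.a.v.\ over the fraction field of $R$
first at $t=0$ and then at $\pi=0$, or in the other order. We show that the
ordinary factors of the result do not depend on the order.

\begin{prop}\label{prop:commute}
Let $A$ be a p.p.a.v.\ over the fraction field of $R$ such that $T_\ell A$ is
unramified on $\Spec R[1/t]$. Let $\overline A$ be its reduction at $\pi=0$, a
p.p.a.v.\ over $k((t))$, and let $A_1$ be the abelian part of $\overline A$.
Assume that the abelian part of $A$ at $t=0$ has good reduction $A_0$ over $k$.
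Then $\dim A_0=\dim A_1$, and every ordinary factor of $A_0$ is a factor of
$A_1$.
\end{prop}

\begin{proof}
The ring $R$ is regular and strictly henselian, and the divisor $t=0$ has generic
characteristic zero. By Abhyankar's lemma \cite[XIII, 5.2--5.3]{SGA1}, the group
$\pi_1(\Spec R[1/t])$ is procyclic of order prime to $p$ and is generated by
inertia at $t=0$. After extracting a root of $t$ of order prime to $p$, we may
assume that a generator $\sigma$ acts unipotently on $T_\ell A$.

Let $S$ be the normalized graph of the moduli map
$\Spec R\dashrightarrow\cA_g^*$, and let $E$ be its fiber over the closed point.
It is connected. The strict transforms of $t=0$ and of $\pi=0$ meet $E$ at points
with images $A_0$ and $A_1$ in $\cA_g^*$. If $E$ is a point, we are done.
Otherwise, let $C$ be the normalization of a component of $E$. It suffices to
show that the dimension and the ordinary factors are constant along
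$C\to\cA_g^*$.

Let $v$ be the valuation defined by this component. Since $v(t)>0$, the inertia
group of $v$ acts on $T_\ell A$ through an open subgroup of the group
topologically generated by $\sigma$. Hence $A$ has semiabelian reduction at $v$,
and the Tate module of that reduction is $\ker(\sigma-1)$. The whole Galois group
acts trivially on this kernel. So all $\ell$-power torsion points of the abelian
part $G$ at $v$ are rational over $k(C)$.

By the Lang--N\'eron theorem, $G(k(C))$ is finitely generated modulo the
$k$-points of the $k(C)/k$-trace $G_0$ of $G$. The divisible group
$G[\ell^\infty]$ thus comes from $G_0$, and $G$ is isogenous to $G_0$. It follows
that $G$ extends to a principally polarized abelian scheme over $C$, with an
isogeny
\[
\tau:G_0\times C\longrightarrow G .
\]
The map $C\to\cA_g^*$ classifies the fibers of $G$. In particular the dimension
is constant.

Let $\iota:P\to G_e$ be an ordinary factor of one fiber. Choose $n>0$ and
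$\psi_0:P\to G_0$ with $\tau_e\psi_0=n\iota$, and put
$\psi=\tau\psi_0:P\times C\to G$. We claim that $\psi$ kills $P[n]$. It does so
over $e$, and $P[n]$ is a product of a constant group and of groups $\mu_{p^a}$.

Let $x\in P[n](k)$. The kernel of $\tau$ is finite and flat over $C$, and lies in
$G_0[m]\times C$ for some $m$. Its part supported on $\{\psi_0(x)\}\times C$ is
open and closed, and is nonempty over $e$. So this part surjects onto $C$, and
$\psi(x)=0$.

Next, the restriction $\mu_{p^a}\times C\to G[p^a]$ of $\psi$ has a Cartier dual
$G[p^a]^D\to\ZZ/p^a$. The preimage of the complement of $0$ is finite and flat
over $C$, and is empty over $e$. So it is empty, and the claim follows.

Thus $\psi=n\psi'$ for a homomorphism $\psi':P\times C\to G$ with
$\psi'_e=\iota$. The equality $\psi'^*\Theta_G=\Theta_P$ holds over $e$, hence
everywhere by rigidity. So $P$ is a factor of every fiber of $G$.
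\end{proof}

By a \emph{system} we mean an affine space $\Aff$ of equations over $W$, together
with an open subset $B$, with $B_k\ne\emptyset$, carrying a family as in
\S\ref{ss:families}. Data over $W$ are called \emph{general} if their reduction
lies in a suitable dense open subset over $k$.

\begin{prop}\label{prop:criterion}
Let $c:\Aff^1_W\to\Aff$ be a morphism to a system. Assume that:
\begin{enumerate}
\item[(a)] $c(1)$ reduces to a point of $B^\circ$;
\item[(b)] $c$ maps $\Spec W[[t]][1/t]$ into $B$;
\item[(c)] over $\CC$, the family has a semistable reduction at $t=0$ as in Lemma
\ref{lem:limit}, all of whose components are complex fibers of models;
\item[(d)] one of these components is birational to $\cY_\CC$ for a seed $\cY$.
\end{enumerate}
Then $\Jb(\cX)$ is not a Jacobian for a general member $\cX$ of the system. If
moreover the abelian part at $t=0$ is $J(\cY_\CC)$, then a general member is a
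seed.
\end{prop}

\begin{proof}
Let $A$ over $\CC(t)$ be the generic fiber of the family of intermediate
Jacobians. The class $\alpha$ is algebraic on every complex fiber. Relative
Hilbert schemes have countably many components, so $\alpha$ is represented by a
cycle over a finite extension of $\CC(t)$, and by push-forward over $\CC(t)$
itself. Both $A$ and this cycle descend to some $O[1/p](t)$. Hence $V_\ell A$ is
isomorphic to $H^3(\QQ_\ell(2))$ of the geometric generic fiber as a Galois
module. By (b), it is unramified on $\Spec R[1/t]$. By (c) and Lemma
\ref{lem:limit}, Proposition \ref{prop:commute} applies to $A$.

Some indecomposable factor $P$ of $J(\cY_\CC)$ has a reduction $\overline P$
which is not a Jacobian. Then $P$ is not a Jacobian either. By (d) and birational
invariance, $P$ is a factor of the abelian part of $A$ at $t=0$. Since
$\overline P$ is ordinary, it is a factor of $A_1$. So $A_1$ is not a Jacobian,
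and neither is $\overline A$. Under the last hypothesis, $A_1\simeq\Jb(\cY)$ is
ordinary, and hence so is $\overline A$.

By (a), the generic point of $c_k$ lies in $B^\circ$, and $\varphi$ maps it to
the moduli point of $\overline A$. Being ordinary and not being a Jacobian are
open conditions, and $B_k$ is irreducible. The assertions follow.
\end{proof}

\section{The irrational families}

We now construct the morphisms $c$. In each case the coefficients of the highest
powers of $t$ are general members of the linear systems concerned, which gives
(a).

We use Bertini's theorem in the following form, valid in all characteristics: a
general member of a linear or affine system is smooth wherever the ambient
variety is smooth and the varying part of the system generates $1$-jets. A
\emph{node} is a threefold hypersurface singularity with nondegenerate quadratic
part. For example, let $u=v=0$ be a smooth surface in a smooth fourfold, and let
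$F$, $G$ be general sections of line bundles whose sections generate $1$-jets.
Then the singularities of $uF+vG=0$ are nodes at the points $u=v=F=G=0$.

By properness, (b) can be checked near the fiber over the closed point of
$\Spec W[[t]]$. There our families will be smooth, or will have one of the
following forms in \'etale coordinates over $W[[t]]$:
\begin{equation}\label{eq:local}
f(x)+tg=0,\qquad uv=t,\qquad uv=ts .
\end{equation}
Here $g$ is a unit, $f\in(x_1,\dots,x_4)^2$ has nondegenerate quadratic part, and
$u,v,s$ are coordinates. In each case the nonsmooth locus is contained in $t=0$.
In the first case, for instance, the vanishing of the partial derivatives gives
$x_i\in(t)$, hence $f\in(t^2)$, hence $t=0$.

We call $c$ \emph{nodal} if only the first form occurs. Then (c) holds as well.
Indeed, after adjoining $\sqrt t$ and blowing up the nodes, the central fiber
consists of the resolution of the nodal threefold and of smooth quadrics, which
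meet it along quadric surfaces. All of them are smooth over $W$.

\subsection{Two families of seeds}

For $m\in\{0,1,3\}$, let $D_m$ be the system of equations
\[
w^2+Qw+F=0\quad\text{in }\PP(1,1,1,1,2),
\]
where the quadric $Q$ vanishes, and the quartic $F$ is singular, at $m$ fixed
coordinate points of $\PP^3$. For $m\in\{0,1,2\}$, let $T_m$ be the system of
divisors of bidegree $(2,2)$ in $\PP^2\times\PP^2$ which are singular at the
coordinate points $(e_i,e_i)$, $0\le i<m$. In both cases, $B$ is the locus where
the $m$ assigned points are nodes and there are no other singularities. The
family over $B$ is obtained by blowing up the assigned nodes.

\begin{prop}\label{prop:seeds}
For $D_m$ and $T_m$ we have $B_k\neq\emptyset$, and a general member is a seed.
\end{prop}

\begin{proof}
Let $L,Q,C$ be general forms of degrees $1,2,3$ on $\PP^3_W$. The double solid
\[
w(w+Q)+LC=0
\]
has six nodes, at $w=L=Q=C=0$. Substituting $w=Lz$, we obtain the general cubic
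threefold $\cY=\{Lz^2+Qz+C=0\}$ through a given point. As is classical, the
blow-up of $\cY$ at this point is a small resolution of the double solid.

The nodes lie on a smooth conic, so we can move $m$ of them to coordinate points.
The equation then belongs to $D_m$. Add to it $t(Q'w+F')$, with $(Q',F')$ general
in $D_m$. The quartics $F'$ have no base point other than the assigned points,
since they include the squares of the quadrics through these points. So $F'$ is a
unit at the remaining nodes, and after the assigned nodes are blown up we have a
nodal family. In particular $B_k\ne\emptyset$. The abelian part at $t=0$ is
$J(\cY_\CC)$, so Lemma \ref{lem:cubic} and Proposition \ref{prop:criterion}
apply.

For $T_m$, start from $uF+vG=0$, where $u,v,F,G$ are general of bidegrees
$(1,0)$, $(0,1)$, $(1,2)$, $(2,1)$. There are five nodes. In the chart $u=v=1$,
with coordinates $x_1,x_2,y_1,y_2$, the equation is a general polynomial of
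degree $3$ having no cubic term in $x$ alone or in $y$ alone. It defines a
general cubic threefold $\cY$ through two given skew lines. Every smooth cubic
threefold contains two skew lines, so $\cY$ is a seed. Its blow-up along the two
lines is a small resolution of our divisor.

On the surface $u=v=0$, the curves $F=0$ and $G=0$ are graphs over the second and
the first factor respectively. Hence two distinct nodes have distinct projections
to both factors, and we can move $m$ of them to the assigned points. The forms of
bidegree $(1,1)$ through these points have no other base point, so neither has
$T_m$. We add $t$ times a general equation in $T_m$ and conclude as before.
\end{proof}

The systems $D_0$, $D_1$ and $T_0$ give members of the families 1-12, 2-8 and
2-6.

\subsection{Nodal degenerations}

\begin{prop}\label{prop:nodal}
Each of the families {\rm 1-11}, {\rm 1-5}, {\rm 1-4} and {\rm 3-1} contains a
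threefold $X$ such that $J(X)$ is not a Jacobian.
\end{prop}

\begin{proof}
In each case we give a nodal $c$ whose central fiber is birational to a seed, and
apply Proposition \ref{prop:criterion}.

\smallskip\noindent\emph{Double Veronese cones.}
The system is that of sextics in $\PP(1,1,1,2,3)$, with coordinates
$x_0,x_1,x_2,w,y$. For general forms $a_i(x)$ of degree $i$, consider
\begin{equation}\label{eq:V1}
y^2+a_1wy+a_3y+w^3+a_2w^2+a_4w=0 .
\end{equation}
This hypersurface is smooth at its only point with $x=0$. Where $x\neq0$ and
$w\ne0$, the varying terms generate $1$-jets. Where $w=0$ and $y\ne0$, we have
$a_3=-y$, and the derivative in $y$ is $y\neq0$. So the singularities are the
twelve nodes $w=y=a_3=a_4=0$. Adding $t$ times a general sextic gives a nodal
$c$.

The substitution $y=wz$ transforms \eqref{eq:V1} into
\[
w^2+(z^2+a_1z+a_2)w+(a_3z+a_4)=0 .
\]
A general member of $D_0$ can be brought to this form. Indeed, it is unramified
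over $(0:0:0:1)$. We translate $w$ by a multiple of $z^2$ to remove the term
$z^4$ of $F$, and rescale $w$ to make $Q$ monic in $z$. Translations of $w$ by
$z\,l(x)$ and then by $q(x)$, with $l$ linear and $q$ quadratic, remove the terms
of $F$ of degrees $3$ and $2$ in $z$. Thus \eqref{eq:V1} is birational to a seed.

\smallskip\noindent\emph{Gushel--Mukai threefolds.}
Put $x_{ij}=x_iy_j$ on $\PP^2\times\PP^2$. For $m=1,2$, let $V_m\subset\PP^{8-m}$
be the image of the birational projection which forgets the $x_{ii}$ with $i<m$.
The products of two remaining coordinates are exactly the monomials of bidegree
$(2,2)$ that are singular at the assigned points. So a general quadric section of
$V_m$ is birational to a general member of $T_m$, which is a seed.

The fourfold $V_1$ is the section $p_{12}=p_{34}=0$ of $\Gr(2,5)$, with
\[
(p_{13},p_{14},p_{15},p_{23},p_{24},p_{25},p_{35},p_{45})
=(x_{11},x_{12},x_{10},x_{21},x_{22},x_{20},x_{01},x_{02}).
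\]
It is singular at a $2$-plane exactly when that plane lies in the kernel of a
nonzero alternating form $\lambda p_{12}+\mu p_{34}$. This forces $\lambda\mu=0$
and gives two disjoint lines. Near either line, one of the two equations is a
$2\times2$ determinant in four local coordinates of $\Gr(2,5)$, and the other is
a fifth coordinate. Hence a general quadric section $Q=0$ has four nodes, and
\[
p_{12}+tl_1=p_{34}+tl_2=Q+tQ'=0
\]
is nodal for general linear forms $l_1,l_2$ and a general quadric $Q'$.

\smallskip\noindent\emph{Intersections of three quadrics.}
The fourfold $V_2\subset\PP^6$ has the equations
\[
q_1=x_{01}x_{22}-x_{02}x_{21},\qquad q_2=x_{10}x_{22}-x_{12}x_{20}.
\]
Its singular locus consists of five lines. Four of them form the intersections of
the vertex of one quadric with the other quadric. At their general points $V_2$
is transversally a node. The fifth is the line with coordinates $x_{01},x_{10}$.
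At its general point we eliminate $x_{22}$ and get the equation
$x_{10}x_{02}x_{21}=x_{01}x_{12}x_{20}$, which is again transversally a node. So
a general quadric section $Q=0$ has ten nodes, and
\[
q_1+tQ_1=q_2+tQ_2=Q+tQ_3=0
\]
is nodal for general quadrics $Q_i$. Up to a unit, the value of $g$ in
\eqref{eq:local} at a node is that of $Q_1$, $Q_2$ or $x_{10}Q_1-x_{01}Q_2$.

\smallskip\noindent\emph{Double covers of $(\PP^1)^3$.}
The system is $w^2+aw+b=0$, with $a$ and $b$ of tridegrees $(1,1,1)$ and
$(2,2,2)$. Take $(a,b)$ general among the pairs such that $a$ vanishes and $b$ is
singular at $q=(\infty,\infty,\infty)$. In affine coordinates this means
$\deg a\le2$ and $\deg b\le4$. These are precisely the affine equations of the
system $D_3$, so our threefold is birational to a seed.

It has a node over $q$. Over each of the three lines through $q$, its equation is
$w^2+\lambda uw+\mu u^2=0$, with $\lambda,\mu$ general and $u$ a linear form
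vanishing at $q$. So the cover is \'etale there away from $q$. Outside these
lines, the projection of the Segre variety from $q$ is an immersion, because that
variety is cut out by quadrics. Hence the terms $aw+b$ generate $1$-jets there,
and the node is the only singularity. Adding $t(a'w+b')$, with $(a',b')$ general,
gives a nodal $c$.
\end{proof}

\subsection{Reducible degenerations}

\begin{prop}\label{prop:reducible}
Each of the families {\rm 1-2}, {\rm 1-3}, {\rm 1-1} and {\rm 2-2} contains a
threefold $X$ such that $J(X)$ is not a Jacobian.
\end{prop}

\begin{proof}
For quartics and for complete intersections of type $(2,3)$, take respectively
\[
LC+tF=0\quad\text{in }\PP^4,\qquad\qquad
L_1L_2+tQ=C+tC'=0\quad\text{in }\PP^5 .
\]
Here $L,L_1,L_2$ are linear, $Q$ is a quadric, $C,C'$ are cubics, $F$ is a
quartic, and all are general. The central fiber has two smooth components, which
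meet transversally along a cubic surface. One of them is a general cubic
threefold. Only the last two forms in \eqref{eq:local} occur. Blowing up one
component gives a semistable family, and changes this component by the blow-up of
a smooth curve. So Proposition \ref{prop:criterion} applies.

The other two systems consist of the double covers $w^2+aw+b=0$ of a threefold
$P$, with $a\in H^0(M)$ and $b\in H^0(M^2)$. We also choose a subvariety
$Z\subset P$, as follows:
\begin{align*}
\text{1-1}:&\quad P=\PP^3, && M=\OO(3), && Z=\text{a plane};\\
\text{2-2}:&\quad P=\PP^1\times\PP^2, && M=\OO(1,2), && Z=\{x_0=y_0=0\}.
\end{align*}
Put $a=a_0+ta_1$ and $b=b_0+tb_1+t^2b_2$. The coefficients are general, subject
to the conditions that $a_0$ and $b_1$ vanish on $Z$ and that $b_0$ vanishes
doubly on $Z$. Let $\widetilde P$ be the blow-up of $P\times\Aff^1$ along
$Z\times0$, with exceptional divisor $E$. Then $a$ and $b$ define sections of
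$M(-E)$ and of its square. They give a double cover of $\widetilde P$, which
coincides with our family for $t\ne0$.

The central fiber of $\widetilde P$ is $\Bl_ZP\cup E$. On $E$, the bundle $M(-E)$
is the tautological quotient bundle of $\OO(2)\oplus\OO(3)$ over $\PP^2$ in the
first case, and of $\OO(2)\oplus\OO(1)\oplus\OO(2)$ over $\PP^1$ in the second.
It is very ample, and $a,b$ restrict to general sections. So the cover is smooth
over $E$ and over $E\cap\Bl_ZP$. Over $E$ it is a conic bundle over $\PP^2$,
respectively a quadric surface bundle over $\PP^1$. Over $E\cap\Bl_ZP$ it is a
del Pezzo surface of degree $2$, respectively a conic bundle over $\PP^1$.

It remains to describe the cover over $\Bl_ZP$. In the first case it is a general
member of $D_0$. In the second case write
\[
a_0=x_0Q_2+x_1y_0Q_1,\qquad b_0=x_0^2F_4+x_0x_1y_0F_3+x_1^2y_0^2F_2,
\]
with general forms $Q_i(y),F_i(y)$ of degree $i$. Put $z=x_1y_0/x_0$. This
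identifies $\Bl_ZP$ with the blow-up of the space $\PP^3$ with coordinates
$(y:z)$ at the point $y=0$ and along the line $z=y_0=0$. The cover becomes the
pull-back of the general member
\[
w^2+(Q_2+zQ_1)w+(F_4+zF_3+z^2F_2)=0
\]
of $D_1$. It is thus the blow-up of the corresponding seed along the preimage of
the line, which is a smooth curve.

In both cases the double cover of $\widetilde P$ is therefore smooth or of the
form $uv=t$ at each point of the closed fiber, and conditions (a)--(d) hold.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
By Lemma \ref{lem:cubic} and Propositions \ref{prop:seeds}, \ref{prop:nodal} and
\ref{prop:reducible}, Corollary \ref{cor:open} applies to the twelve families
\[
\text{1-1, 1-2, 1-3, 1-4, 1-5, 1-11, 1-12, 1-13, 2-2, 2-6, 2-8, 3-1}.
\]
Next, take a general double Veronese cone or quartic double solid over $W$, and
blow up the elliptic curve cut out by two coordinates of weight one. We obtain a
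model of a threefold in 2-1 or 2-3. Its $\Jb$ is the product of the former one
and an elliptic curve, so it is not a Jacobian, and Corollary \ref{cor:open}
applies again.

Finally, every member of 2-5, 2-11 or 1-7 is birational to a smooth cubic
threefold. This holds by definition for the first two families, and by \cite{KaT}
for the third. Such a threefold is irrational by \cite[Theorem A]{Ci}.
\end{proof}

\section{The rational families}

We follow the approach of de Fernex and Fusi \cite{dFF}, replacing their
hypothesis of separable rational connectedness by the specialization of
$R$-equivalence.

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Let $X$ belong to one of the 88 families and let $\cX$ be a lift. By Theorems
\ref{thm:Ta} and \ref{thm:complex}, the generic fiber of $\cX$ is rational over
some $O[1/p]$. Ruledness specializes, by Matsusaka's theorem \cite[IV.1.6]{Ko1}.
So $X$ is birational to $S\times\PP^1$ for a smooth projective surface $S$.

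Put $F=k(X)$. Let $O'$ be the completed local ring of $\cX$ at the generic point
of $X$; its residue field is $F$. Let $\eta\in X(F)$ be the tautological point
and let $x\in X(k)$. By Hensel's lemma, both lift to $O'$-points whose generic
points lie in an open subset isomorphic to an open subset of $\PP^3$. These
generic points are $R$-equivalent. Specialization on a projective scheme over a
discrete valuation ring respects $R$-equivalence \cite{Ko2}, so $\eta$ and $x$
are $R$-equivalent in $X(F)$.

Let $\omega\in H^0(X,(\Omega_X^1)^{\otimes m})$ with $m\ge1$. Its pull-back under
a $k$-morphism $\PP^1_F\to X$ is a section of
\[
\big((\Omega^1_{F/k}\otimes_F\OO)\oplus\OO(-2)\big)^{\otimes m},
\]
hence is a constant element of $(\Omega^1_{F/k})^{\otimes m}$. Thus $\omega$ has
the same pull-back at $R$-equivalent points. We get $\eta^*\omega=x^*\omega=0$,
that is, $\omega=0$.

It follows that $H^0(S,\Omega_S^1)=H^0(S,\omega_S^{2})=0$. The first equality
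shows that the Albanese variety of $S$ is trivial. The second gives
$H^2(S,\OO_S)=0$, so the Picard scheme of $S$ is smooth and $H^1(S,\OO_S)=0$. By
the Castelnuovo--Zariski criterion $S$ is rational, and so is $X$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab} S. Abhyankar, \emph{Resolution of singularities of embedded
algebraic surfaces}, Academic Press, 1966.

\bibitem{ACMV} J. Achter, S. Casalaina-Martin, C. Vial, \emph{Decomposition of
the diagonal, intermediate Jacobians, and universal codimension-2 cycles in
positive characteristic}, arXiv:2007.07470.

\bibitem{AB} A. Alzati, M. Bertolini, \emph{On the rationality of Fano 3-folds
with $B_2\ge2$}, Matematiche (Catania) 47 (1992), 63--74.

\bibitem{Be} A. Beauville, \emph{Vari\'et\'es de Prym et jacobiennes
interm\'ediaires}, Ann. Sci. \'Ecole Norm. Sup. 10 (1977), 309--391.

\bibitem{BW} O. Benoist, O. Wittenberg, \emph{The Clemens--Griffiths method over
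non-closed fields}, Algebr. Geom. 7 (2020), 696--721.

\bibitem{BMS} B. Bhatt, M. Morrow, P. Scholze, \emph{Integral $p$-adic Hodge
theory}, Publ. Math. IH\'ES 128 (2018), 219--397.

\bibitem{BS} S. Bloch, V. Srinivas, \emph{Remarks on correspondences and
algebraic cycles}, Amer. J. Math. 105 (1983), 1235--1253.

\bibitem{Ci} T. Ciurca, \emph{Prym varieties and cubic threefolds over $\ZZ$},
arXiv:2409.15580.

\bibitem{CG} C. H. Clemens, P. Griffiths, \emph{The intermediate Jacobian of the
cubic threefold}, Ann. of Math. 95 (1972), 281--356.

\bibitem{Co} A. Collino, \emph{A cheap proof of the irrationality of most cubic
threefolds}, Boll. Un. Mat. Ital. B 16 (1979), 451--465.

\bibitem{CP} V. Cossart, O. Piltant, \emph{Resolution of singularities of
threefolds in positive characteristic I}, J. Algebra 320 (2008), 1051--1082.

\bibitem{dFF} T. de Fernex, D. Fusi, \emph{Rationality in families of
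threefolds}, Rend. Circ. Mat. Palermo 62 (2013), 127--135.

\bibitem{FC} G. Faltings, C.-L. Chai, \emph{Degeneration of abelian varieties},
Springer, 1990.

\bibitem{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe
fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem{Il} L. Illusie, \emph{Ordinarit\'e des intersections compl\`etes
g\'en\'erales}, in The Grothendieck Festschrift II, Birkh\"auser, 1990.

\bibitem{IP} V. Iskovskikh, Yu. Prokhorov, \emph{Fano varieties}, Encyclopaedia
Math. Sci. 47, Springer, 1999.

\bibitem{KaT} A. Kanemitsu, H. Tanaka, \emph{Prime Fano threefolds of genus 8 in
positive characteristic}, arXiv:2604.08817.

\bibitem{KT} T. Kawakami, H. Tanaka, \emph{Liftability and vanishing theorems for
Fano threefolds in positive characteristic I, II}, arXiv:2503.10236,
arXiv:2404.04764.

\bibitem{Ko1} J. Koll\'ar, \emph{Rational curves on algebraic varieties},
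Springer, 1996.

\bibitem{Ko2} J. Koll\'ar, \emph{Specialization of zero cycles}, Publ. Res. Inst.
Math. Sci. 40 (2004), 689--708.

\bibitem{Mu} J. P. Murre, \emph{Reduction of the proof of the non-rationality of
a non-singular cubic threefold to a result of Mumford}, Compositio Math. 27
(1973), 63--82.

\bibitem{Oo} F. Oort, \emph{Subvarieties of moduli spaces}, Invent. Math. 24
(1974), 95--119.

\bibitem{Ta} H. Tanaka, \emph{105 families of Fano threefolds in positive
characteristic}, arXiv:2609.27942.

\bibitem{Zh} Y. Zhang, \emph{Rationality of Fano threefolds and intermediate
Jacobians}, arXiv:2611.37782.

\end{thebibliography}

\end{document}
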